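\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,mathtools,algorithm,algorithmic,cite}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\opt}{\mathrm{OPT}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Fitting a time-series with $k$ exponentials\\ in polynomial time without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fitting a noisy time-series by a sum of $k$ complex exponentials is a non-convex problem.
Known polynomial-time guarantees either depend on the separation of the exponents or apply to an output that is not a sum of $k$ exponentials.
We show that neither concession is necessary.
We introduce liftProny, a polynomial-time algorithm that always returns a sum of $k$ exponentials.
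From $L$ samples with Gaussian noise of variance $\sigma^2$, it recovers every $k$-term signal with total squared error $\mathcal{O}(\sigma^2k\log^3L)$, with no assumption on the exponents, the amplitudes or the signal-to-noise ratio.
This is within two logarithmic factors of the minimax risk over all estimators, efficient or not.
On arbitrary data, the same algorithm approximates the best $k$-term least-squares fit within a factor $\mathcal{O}(\sqrt k\log L)$, which improves to $\mathcal{O}(\varepsilon^{-1/2}\log^2L)$ if $(1+\varepsilon)k$ terms are allowed.
The method treats delayed windows of the data as a family of series with a common generator, and estimates them simultaneously.
\end{abstract}

\begin{IEEEkeywords}
Prony's method, non-asymptotic performance analysis, super-resolution, proper learning, semidefinite relaxation.
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}

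\IEEEPARstart{D}{escribing} measured data by a few damped or undamped oscillations is one of the oldest problems of signal processing.
It arises in spectroscopy, in array processing and in the identification of linear systems.
One observes $y[\ell]=x[\ell]+\eta[\ell]$ for $0\le\ell<L$, where $\eta$ is noise and
\begin{equation}\label{eq:model}
x[\ell]=\sum_{j=1}^k a_jw_j^\ell,\qquad w_j\in\C,\quad a_j\in\C^d,
\end{equation}
and one wants a model of the same form.
The classical case has $d=1$ channel.
Without noise, Prony solved the problem in 1795~\cite{prony}.

With noise, the nodes $w_j$ cannot be resolved once they are too close~\cite{moitra}.
The signal itself, however, can still be estimated.
For $d=1$ and Gaussian noise of variance $\sigma^2$, the minimax squared error over all signals~\eqref{eq:model} is $\sigma^2k$ up to logarithmic factors~\cite{ostrovskii}.

This work is about \emph{proper} estimation: can that error be reached in polynomial time by an estimate that is itself of the form~\eqref{eq:model}, with the same $k$?
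Only a proper estimate supplies $k$ nodes and amplitudes, or a dynamical system of order $k$.
To our knowledge the question has remained open.
Earlier work falls into three groups.

The first group is proper but needs good conditioning.
The guarantees for the matrix pencil method, ESPRIT and the Ho--Kalman algorithm~\cite{moitra,liliao,oymak} deteriorate with the smallest relevant singular value of a Vandermonde or Hankel matrix, which can be arbitrarily small.
Adamjan--Arov--Krein theory~\cite{aak} needs no separation, but concerns infinite decaying sequences and the Hankel operator norm.

The second group needs no separation but is not proper.
Adaptive filtering, developed by Juditsky, Nemirovski and coauthors~\cite{harchaoui}, culminates in the work of Ostrovskii~\cite{ostrovskii}, which is the closest to ours.
His estimator has squared error $\mathcal{O}(\sigma^2k\log L\,\log^2(ek)\log(eL/k))$, but it is a filtered copy of the data and need not be of low order.
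Fourier interpolation~\cite{ckps,sswz,zhang,cai1,cai2} treats real frequencies and adversarial noise with few samples.
Its polynomial-time algorithms do not restrict the output to $k$ terms, and output sparsity $k$ has required exponential time, see Table~1 of ref.~\cite{sswz}.

The third group attacks the least-squares problem directly, through local methods for structured low-rank approximation~\cite{markovsky}.
Global convergence is known under additional assumptions on the system~\cite{hardt}.
We are not aware of a polynomial-time method with a worst-case approximation ratio.

Here we answer the question affirmatively, and obtain such a ratio as well.
Our method has parallels with the work of Fuksa, Eisert and Roth on matrix exponential time-series~\cite{fer}.
They remove the dependence on spectral separation by analysing many series with a common generator \emph{simultaneously}, and they point out that such series can be produced by delays.
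Their sharpest estimate comes from letting a sum over time collapse to its boundary terms.
We consider a single series, where their linear independence assumption is unavailable.
We take $\mathcal{O}(\log L)$ windows of the data.
Each windowed sum telescopes to two boundary terms, and all of these terms share one denominator, the characteristic polynomial of the generator.
Fitting them together is a quadratic feasibility problem, which we relax to a semidefinite program.
The main step of the proof shows that \emph{every} solution of the relaxation is accurate, because a polynomial of degree $\mathcal{O}(k)$ can vary quickly in only a few places.

Several ingredients are borrowed from elsewhere.
Clearing the denominator goes back to Prony and Levy~\cite{levy}.
Convex relaxations of rational fitting appear in refs.~\cite{sou,lawson}, and our Gaussian rounding follows ref.~\cite{luo}.
Uniform constraints on residual correlations are familiar from the Dantzig selector~\cite{dantzig}, and windows shrinking towards the ends of the record are used in ref.~\cite{ostrovskii}.

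We recall the statistical limits in Section~\ref{sec:lower} and describe the algorithm in Section~\ref{sec:alg}.
Section~\ref{sec:guarantees} states and proves the guarantees, and Section~\ref{sec:discussion} discusses what they leave open.

\section{Notation}\label{sec:notation}
\noindent
Throughout, $1\le k<L$, and $C$ denotes a universal constant that may change between occurrences.
Intervals $[s,s')$ consist of integers.
For a series $x\in(\C^d)^L$ and an interval $I\subseteq[0,L)$ we put
\begin{equation}
\|x\|^2\coloneqq\sum_\ell\|x[\ell]\|^2,\qquad x_I(z)\coloneqq\sum_{\ell\in I}x[\ell]z^\ell,
\end{equation}
and we abbreviate $x_{[0,L)}(z)$ to $x(z)$.
The $L$-th roots of unity form the set $\T_L$.
The values $x(z)$ on $\T_L$ can be prescribed freely and determine $x$, with $\|x\|^2=L^{-1}\sum_{z\in\T_L}\|x(z)\|^2$.
The norm of a polynomial is the Euclidean norm of its coefficients.
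All Gaussian variables are complex, centred and circularly symmetric.

A non-zero polynomial $q(z)=\sum_{j=0}^kq_jz^j$ \emph{annihilates} $x$ if
\begin{equation}
\sum_{j=0}^kq_j\,x[\ell-j]=0\qquad\text{for }k\le\ell<L.
\end{equation}
The series that have such an annihilator form a closed set $\X_k$.
It contains all signals~\eqref{eq:model} and their limits, such as polynomially modulated exponentials.
If $q$ has $k$ distinct non-zero roots, then $x$ has the form~\eqref{eq:model} and the $w_j$ are the reciprocals of these roots.

\section{Lower bounds on estimation}\label{sec:lower}
\noindent
We first record the standard benchmark, which holds whether or not the estimator is proper or efficient.

\begin{theorem}[Statistical lower bound]\label{thm:lower}
Let the entries of $\eta$ be independent Gaussians of variance $\sigma^2$.
Every estimator $\hat x$ based on $y=x+\eta$ satisfies
\begin{equation}
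\sup_{x\in\X_k}\Pr\left[\|\hat x-x\|^2\ge\tfrac12\sigma^2kd\right]\ge\tfrac12 .
\end{equation}
\end{theorem}
\begin{proof}
The series vanishing for $\ell\ge k$ form a subspace of $\X_k$ of dimension $kd$.
On a subspace, the orthogonal projection of $y$ is minimax for every loss that is non-decreasing in $\|\hat x-x\|$, by Anderson's lemma~\cite{ih}.
Its squared error is $\sigma^2$ times a Gamma variable of shape $kd$, whose median exceeds $kd/2$.
\end{proof}

For $d=1$, restricting the nodes to $\T_L$ gives a sparse-vector problem and the sharper lower bound of order $\sigma^2k\log(eL/k)$, see ref.~\cite{ostrovskii}.

\section{LiftProny algorithm}\label{sec:alg}
\noindent
The algorithm rests on the following description of $\X_k$.

\begin{lemma}[Telescoping of windowed sums]\label{lem:tele}
(a) If $q$ annihilates $x$, there are $\C^d$-valued polynomials $p_0,\dots,p_L$ of degree less than $k$, with $\|p_s\|\le2\sqrt{k+1}\,\|q\|\|x\|$, such that for all $0\le s<s'\le L$
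\begin{equation}\label{eq:tele}
q(z)\,x_{[s,s')}(z)=z^sp_s(z)-z^{s'}p_{s'}(z).
\end{equation}
(b) Suppose $\deg q\le k$, $\deg p<k$, and $q$ has no zero in $\T_L$.
Then $q$ annihilates the series defined by $x(z)=p(z)/q(z)$ on $\T_L$.
\end{lemma}
\begin{proof}
By definition, $q$ annihilates $x$ exactly when the coefficients of $z^k,\dots,z^{L-1}$ in $q(z)x(z)$ vanish.
In that case $qx=p_0-z^Lp_L$ with $\deg p_0,\deg p_L<k$.
The polynomial
\begin{equation}
p_0-q\,x_{[0,s)}=q\,x_{[s,L)}+z^Lp_L
\end{equation}
has degree less than $s+k$ by its first form, and is divisible by $z^s$ by its second.
Calling it $z^sp_s$ gives~\eqref{eq:tele}.
The norm bound follows from $\|qx_I\|\le\sqrt{k+1}\,\|q\|\|x\|$.

For (b), we have $qx\equiv p$ modulo $z^L-1$.
Since $\deg(qx)<L+k$, the reduction does not affect the coefficients of $z^k,\dots,z^{L-1}$, so these vanish.
\end{proof}

Let $\mathcal{M}\coloneqq\{k,2k,4k,\dots\}\cap[1,L)$.
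Our family of windows $\mathcal{I}$ consists of $[0,L)$ and, for each $m\in\mathcal{M}$, of $[0,m)$ and $[L-m,L)$.
We measure noise in the \emph{window norm}
\begin{equation}
\|x\|_\w\coloneqq\max_{I\in\mathcal{I},\ z\in\T_{2L}}\frac{\|x_I(z)\|}{\sqrt{|I|}}.
\end{equation}
Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:norms}
L^{-1/2}\|x\|\le\|x\|_\w\le\|x\|.
\end{equation}

The unknowns are a polynomial $q$ of degree at most $k$ and, for each endpoint $s$ of a window, a $\C^d$-valued polynomial $p_s$ of degree less than $k$.
We collect their coefficients in a vector $v\in\C^n$, where $n=\mathcal{O}(kd\log L)$.
For $I=[s,s')\in\mathcal{I}$, the residual
\begin{equation}
\rho_I(z)\coloneqq q(z)y_I(z)-z^sp_s(z)+z^{s'}p_{s'}(z)
\end{equation}
is linear in $v$.
If $v$ comes from a series $x\in\X_k$ through Lemma~\ref{lem:tele}, then $\rho_I=q\,(y-x)_I$.

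We now let $v$ be a Gaussian vector with covariance matrix $M$.
For $\lambda>0$, let $\mathcal{K}_\lambda$ be the set of positive definite $M$ with
\begin{equation}\label{eq:sdp}
\E\|\rho_I(z)\|^2<\lambda^2|I|\,\E|q(z)|^2\quad\text{for all }I\in\mathcal{I},\ z\in\T_{2L}.
\end{equation}
These inequalities are linear in $M$, so $\mathcal{K}_\lambda$ is a convex cone.

Given $M\in\mathcal{K}_\lambda$, put $p\coloneqq p_0-p_L$.
We define a centre $\bar x\in(\C^d)^L$ and a variance $V$ by
\begin{align}
\bar x(z)&\coloneqq\frac{\E[p(z)\overline{q(z)}]}{\E|q(z)|^2},\qquad z\in\T_L,\label{eq:centre}\\
V&\coloneqq\frac1L\sum_{z\in\T_L}\frac{\E\|p(z)-q(z)\bar x(z)\|^2}{\E|q(z)|^2}.\label{eq:variance}
\end{align}
Both are explicit functions of $M$.
The centre need not lie in $\X_k$, but the quotient $p/q$ of a random draw does.
This leads to Algorithm~\ref{alg:main}.

\begin{algorithm}
\caption{LiftProny}\label{alg:main}
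\begin{algorithmic}
\REQUIRE $0\ne y\in(\C^d)^L$, order $k$, precision $\delta\in(0,1]$.
\FOR{$\lambda=4\|y\|,\,2\|y\|,\,\|y\|,\dots$ with $\lambda\ge\delta\|y\|$}
\STATE Search for a point of $\mathcal{K}_\lambda$ using Lemma~\ref{lem:search}
\ENDFOR
\STATE $M\gets$ the point found for the smallest successful $\lambda$
\STATE Compute $\bar x$ and $V$ from~\eqref{eq:centre} and~\eqref{eq:variance}
\REPEAT
\STATE Draw a Gaussian vector $v$ with covariance $M$
\STATE $\hat x\gets$ the series with $\hat x(z)=p(z)/q(z)$ on $\T_L$
\UNTIL{$\|\hat x-\bar x\|^2\le4(1+\ln4L)V$}
\RETURN $\hat x$ and its annihilator $q$.
\end{algorithmic}
\end{algorithm}

\subsection{Computational complexity}
\noindent
We count arithmetic operations on real numbers, including square roots and Gaussian draws, and take the roots of unity as given.
The program~\eqref{eq:sdp} has an $n\times n$ matrix variable and $\mathcal{O}(L\log L)$ linear constraints.
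Appendix~\ref{app:search} shows that clustered nodes do not make its feasible set too thin, which gives the following lemma.

\begin{lemma}[Solving the relaxation]\label{lem:search}
Let $\delta\|y\|\le\lambda\le4\|y\|$.
In $\operatorname{poly}(L,d,\log(1/\delta))$ operations, the ellipsoid method either finds a point of $\mathcal{K}_\lambda$ or reports failure.
It finds a point whenever some $x\in\X_k$ has $\|y-x\|_\w\le\lambda/4$.
\end{lemma}

Taking $x=0$ shows that the first search succeeds.
By Lemma~\ref{lem:round} below, the final loop runs at most twice on average.
The expected running time is therefore $\operatorname{poly}(L,d,\log(1/\delta))$.

\section{Performance guarantees}\label{sec:guarantees}
\noindent
Our main result makes no assumption on the data.

\begin{theorem}[Guarantee for liftProny]\label{thm:main}
For every input, the output $\hat x$ of liftProny is almost surely of the form~\eqref{eq:model}, and for all $x\in\X_k$ simultaneously
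\begin{equation}\label{eq:main}
\|\hat x-x\|^2\le Ck\ln(eL)\ln\frac{eL}{k}\,\bigl(\|y-x\|_\w+\delta\|y\|\bigr)^2 .
\end{equation}
\end{theorem}

Random noise is small in the window norm.
This answers the question from the introduction.

\begin{corollary}[Near-minimax proper estimation]\label{cor:gauss}
Let $y=x+\eta$, where $x\in\X_k$ and the entries of $\eta$ are independent Gaussians of variance $\sigma^2$.
Take $\delta\le\min(1,\sigma/\|y\|)$.
For any $\alpha\in(0,1)$, with probability at least $1-\alpha$,
\begin{equation}
\|\hat x-x\|^2\le C\sigma^2k\left(d+\ln\frac L\alpha\right)\ln(eL)\ln\frac{eL}k .
\end{equation}
\end{corollary}

This matches Theorem~\ref{thm:lower} up to logarithmic factors.
For arbitrary data, let $\opt_k\coloneqq\min_{x\in\X_k}\|y-x\|$.

\begin{corollary}[Least-squares approximation ratio]\label{cor:ls}
The output of liftProny with order $k$ satisfies
\begin{equation}\label{eq:ls}
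\|y-\hat x\|\le C\sqrt k\,\ln(eL)\,\bigl(\opt_k+\delta\|y\|\bigr).
\end{equation}
With order $k+r<L$, where $r\ge1$, it satisfies
\begin{equation}\label{eq:bicriteria}
\|y-\hat x\|\le C\sqrt{1+\tfrac kr}\,\ln^2(eL)\,\bigl(\opt_k+\sqrt r\,\delta\|y\|\bigr).
\end{equation}
\end{corollary}

The rest of this section proves these three statements.

\subsection{Variation of vector-valued polynomials}
\noindent
The only property of the order $k$ that we use is the following.
It holds wherever the roots lie, and takes the place of a separation assumption.

\begin{lemma}[Slow variation]\label{lem:slow}
Let $U$ be a polynomial of degree at most $D$ with coefficients in a finite-dimensional Hilbert space.
Let $|\omega|=1$ and $h\ge\max(|\omega-1|,\pi/L)$.
Then
\begin{equation}\label{eq:slow}
\|U(\omega z)-U(z)\|\le\tfrac1{10}\|U(z)\|
\end{equation}
for all but at most $CDLh$ points $z\in\T_L$.
\end{lemma}
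\begin{proof}
First consider a scalar polynomial $u\ne0$ of degree at most $D$.
Put $\epsilon\coloneqq1/40$, and call $z\in\T_L$ \emph{bad} if $|u(\omega z)-u(z)|>\epsilon|u(z)|$.
Bad points stay bad under small perturbations of $u$, so we may assume that no root $\zeta_j$ lies on the unit circle.
Define
\begin{equation}
S(z)\coloneqq\sum_j\frac1{z-\zeta_j},\quad R(z)\coloneqq\sum_j\min\Bigl(1,\frac{h^2}{|z-\zeta_j|^2}\Bigr).
\end{equation}
A disc of radius $2^ih$ with $i\ge0$ contains at most $C2^iLh$ points of $\T_L$.
Summing over dyadic annuli around each root gives $\sum_{z\in\T_L}R(z)\le CDLh$.
Hence at most $CDLh$ points have $R(z)>\epsilon/8$.

Now let $z$ be bad with $R(z)\le\epsilon/8$.
Then $|z-\zeta_j|\ge4h$ for all $j$.
We have $u(\omega z)/u(z)=\prod_j(1+t_j)$, where $t_j\coloneqq(\omega-1)z/(z-\zeta_j)$ satisfies $|t_j|\le\frac14$.
Since $|\ln(1+t_j)-t_j|\le|t_j|^2$, the product equals $e^\tau$ with $|\tau|\le h|S(z)|+\epsilon/8$.
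Badness forces $|\tau|>\ln(1+\epsilon)\ge3\epsilon/4$, so $h|S(z)|\ge5\epsilon/8$.

Every $z'$ on the arc of length $2\pi/L$ centred at $z$ has $|z'-z|\le h$.
Therefore
\begin{equation}
h|S(z')-S(z)|\le\sum_j\frac{h^2}{|z-\zeta_j||z'-\zeta_j|}\le\frac43R(z)\le\frac\epsilon6,
\end{equation}
and $|S|\ge\epsilon/(4h)$ on the whole arc.
A classical weak-type inequality, proved in Appendix~\ref{app:weak}, states that the set where $|S|\ge A$ has normalised measure at most $4D/A$ on the unit circle.
The arcs do not overlap and have measure $1/L$ each, so there are at most $16DLh/\epsilon$ of them.
In total, $u$ has at most $CDLh$ bad points.

For vector-valued $U$, let $\phi$ be a random linear functional such that $\phi(a)$ is Gaussian with variance $\|a\|^2$, and put $u\coloneqq\phi\circ U$.
Suppose that~\eqref{eq:slow} fails at $z$, and let $a\coloneqq U(\omega z)-U(z)$.
With probability at least $e^{-1/4}-e^{-4}>\frac34$, both $|\phi(a)|\ge\frac12\|a\|$ and $|u(z)|\le2\|U(z)\|$ hold, and then $z$ is bad for $u$.
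Taking the expected number of bad points of $u$ completes the proof.
\end{proof}

\subsection{Guarantees for the relaxation}
\noindent
We next show that every feasible $M$ has an accurate centre and a small variance.

\begin{lemma}[Accuracy of feasible points]\label{lem:relax}
Let $M\in\mathcal{K}_\lambda$ and $x\in\X_k$, and put $\Lambda\coloneqq\lambda+\|y-x\|_\w$.
Then
\begin{equation}\label{eq:relax}
\|\bar x-x\|^2+V\le C\Lambda^2k\ln\frac{eL}k .
\end{equation}
\end{lemma}
\begin{proof}
Let $q^\circ$ annihilate $x$.
The series $e^{i\theta\ell}x[\ell]$ is annihilated by $q^\circ(e^{i\theta}z)$, and both sides of~\eqref{eq:relax} are continuous in $x$.
We may therefore assume that $q^\circ$ has no zero in $\T_L$.

For a scalar- or vector-valued linear function $\xi$ of the Gaussian vector $v$, write $\|\xi\|_M^2\coloneqq\E\|\xi\|^2$.
This is a Hilbert space norm.
For $z\in\T_L$, define
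\begin{equation}
F(z)\coloneqq\frac{\|p(z)-q(z)x(z)\|_M^2}{\|q(z)\|_M^2}.
\end{equation}
By~\eqref{eq:centre}, the vector $p(z)-q(z)\bar x(z)$ is uncorrelated with $q(z)$.
Pythagoras' theorem and Parseval's identity give
\begin{equation}\label{eq:biasvar}
\frac1L\sum_{z\in\T_L}F(z)=V+\|\bar x-x\|^2 .
\end{equation}

Let $p_s^\circ$ be the polynomials of Lemma~\ref{lem:tele} for $x$ and $q^\circ$.
We compare the two models through
\begin{equation}
U_s\coloneqq q^\circ p_s-q\,p_s^\circ,\qquad W\coloneqq q^\circ q .
\end{equation}
These are polynomials of degree at most $2k$ whose coefficients are linear functions of $v$.
For $I=[s,s')\in\mathcal{I}$, equation~\eqref{eq:tele} yields
\begin{equation}
z^sU_s-z^{s'}U_{s'}=W\,(y-x)_I-q^\circ\rho_I .
\end{equation}
Together with~\eqref{eq:sdp}, this shows that for all $z\in\T_{2L}$
\begin{equation}\label{eq:pair}
\|U_s(z)-z^{|I|}U_{s'}(z)\|_M\le\Lambda\sqrt{|I|}\,\|W(z)\|_M .
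\end{equation}
On $\T_L$ we have $U_0-U_L=q^\circ(p-qx)$.
Using the full window in~\eqref{eq:pair}, we obtain
\begin{equation}\label{eq:Fmax}
F(z)=\frac{\|U_0(z)-U_L(z)\|_M^2}{\|W(z)\|_M^2}\le\Lambda^2L .
\end{equation}

The shorter windows improve this bound at most points.
We claim that for every $m\in\mathcal{M}$
\begin{equation}\label{eq:level}
\#\{z\in\T_L:F(z)>36\Lambda^2m\}\le CkL/m .
\end{equation}
The reason is that the factor $z^m$ in~\eqref{eq:pair} oscillates faster than the boundary terms, so these cannot cancel each other at two nearby points.

Put $\omega\coloneqq\exp(i\pi\lfloor L/m\rfloor/L)\in\T_{2L}$.
Since $\frac12<m\lfloor L/m\rfloor/L\le1$, we have
\begin{equation}
|\omega-1|\le\pi/m,\qquad|\omega^m-1|\ge\sqrt2 .
\end{equation}
Apply Lemma~\ref{lem:slow} with $h=\pi/m$ to $U_0$, $U_m$, $U_{L-m}$, $U_L$ and $W$.
All five satisfy~\eqref{eq:slow} outside a set of at most $CkL/m$ points.
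Fix $z\in\T_L$ outside this set, and a window $[s,s')\in\mathcal{I}$ of length $m$.
Write $A\coloneqq U_s(z)$, $B\coloneqq U_{s'}(z)$ and
\begin{equation}
b\coloneqq\Lambda\sqrt m\,\|W(z)\|_M,\quad\mu\coloneqq\max(\|A\|_M,\|B\|_M).
\end{equation}
Inequality~\eqref{eq:pair} at the points $z$ and $\omega z$ gives
\begin{align}
\|A-z^mB\|_M&\le b,\\
\|A-\omega^mz^mB\|_M&\le1.1\,b+0.2\,\mu .
\end{align}
Subtracting, we find $\sqrt2\,\|B\|_M\le2.1\,b+0.2\,\mu$.
The first line also gives $\|B\|_M\ge\mu-b$.
Hence
\begin{equation}
\mu\le\frac{2.1+\sqrt2}{\sqrt2-0.2}\,b\le3b .
\end{equation}
The window $[0,m)$ thus yields $\|U_0(z)\|_M\le3b$, and the window $[L-m,L)$ yields $\|U_L(z)\|_M\le3b$.
By~\eqref{eq:Fmax} we get $F(z)\le36\Lambda^2m$, which proves~\eqref{eq:level}.

The largest element of $\mathcal{M}$ is at least $L/2$.
In view of~\eqref{eq:Fmax}, it follows that
\begin{equation}
F(z)\le36\Lambda^2\Bigl(k+\sum_{m\in\mathcal{M}}m\,\mathbf{1}\bigl[F(z)>36\Lambda^2m\bigr]\Bigr).
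\end{equation}
Averaging over $\T_L$ with~\eqref{eq:level} bounds~\eqref{eq:biasvar} by $C\Lambda^2k(1+|\mathcal{M}|)$.
Finally, $|\mathcal{M}|\le1+\log_2(L/k)$.
\end{proof}

\subsection{Guarantees for the rounding}
\noindent
A random denominator can be small at a grid point.
Because it is complex, this costs only a logarithm.

\begin{lemma}[Gaussian rounding]\label{lem:round}
Each draw in Algorithm~\ref{alg:main} almost surely gives a series $\hat x$ of the form~\eqref{eq:model}, and is accepted with probability at least $\frac12$.
\end{lemma}
\begin{proof}
Since $M$ is positive definite, the coefficients of $q$ have a joint density.
Almost surely, $q$ has $k$ distinct non-zero roots, none of them in $\T_L$.
Lemma~\ref{lem:tele}(b) then gives the first claim.

For $z\in\T_L$, the variable $\xi_z\coloneqq|q(z)|^2/\E|q(z)|^2$ is exponential with mean one.
The vector $\Delta_z\coloneqq p(z)-q(z)\bar x(z)$ is uncorrelated and jointly circular Gaussian with $q(z)$, so it is independent of $\xi_z$.
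We have
\begin{equation}
\|\hat x-\bar x\|^2=\frac1L\sum_{z\in\T_L}\frac{\|\Delta_z\|^2}{\E|q(z)|^2}\cdot\frac1{\xi_z}.
\end{equation}
Let $Z$ be the part of this sum over the points with $\xi_z\ge1/(4L)$.
By the union bound, $Z$ is the whole sum with probability at least $\frac34$.
Moreover,
\begin{equation}
\E Z=V\int_{1/(4L)}^\infty\frac{e^{-t}}t\,dt\le(1+\ln4L)V .
\end{equation}
Markov's inequality gives $Z\le4(1+\ln4L)V$ with probability at least $\frac34$.
Both events hold together with probability at least $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $x\in\X_k$ and let $\lambda_0\coloneqq\max(4\|y-x\|_\w,\delta\|y\|)$.
If $\lambda_0\le4\|y\|$, one of the tested values lies in $[\lambda_0,2\lambda_0]$, and its search succeeds by Lemma~\ref{lem:search}.
Otherwise all tested values are below $\lambda_0$.
In both cases the selected value satisfies $\lambda\le2\lambda_0$, so $\Lambda\le9\|y-x\|_\w+2\delta\|y\|$.
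The acceptance test ensures
\begin{equation}
\|\hat x-x\|^2\le8(1+\ln4L)V+2\|\bar x-x\|^2 .
\end{equation}
Lemmas~\ref{lem:relax} and~\ref{lem:round} now give the theorem.
\end{proof}

\subsection{Guarantees for Gaussian and adversarial noise}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
Each vector $\eta_I(z)/\sqrt{|I|}$ has $d$ independent Gaussian entries of variance $\sigma^2$.
By Gaussian concentration, its norm exceeds $\sigma(\sqrt d+\sqrt t)$ with probability at most $e^{-t}$.
A union bound over the at most $CL\ln(eL)$ pairs $(I,z)$ gives $\|\eta\|_\w^2\le C\sigma^2(d+\ln(L/\alpha))$ with probability at least $1-\alpha$.
Insert this into~\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ls}]
Let $x\in\X_k$ attain $\opt_k$.
Then~\eqref{eq:ls} follows from~\eqref{eq:main}, \eqref{eq:norms} and the triangle inequality.

For~\eqref{eq:bicriteria} we construct a better comparison series by matching pursuit~\cite{mallat}.
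This is part of the analysis only.
Put $\nu\coloneqq\opt_k/\sqrt r$ and start from $g\coloneqq y-x$.
As long as the orthogonal projection of $g$ onto $\{(aw^\ell)_\ell:a\in\C^d\}$ has norm above $\nu$ for some $w\in\C$, subtract that projection from $g$.
Each step lowers $\|g\|^2$ by more than $\nu^2$, so there are at most $r$ steps.
Multiplying annihilators shows that $x'\coloneqq y-g$ lies in $\X_{k+r}$.
The final residual satisfies $\|g\|\le\opt_k$ and
\begin{equation}\label{eq:mp}
\|g(w)\|\le\nu\Bigl(\sum_{\ell<L}|w|^{2\ell}\Bigr)^{1/2}\qquad\text{for all }w\in\C .
\end{equation}

Let $1\le m\le L$ and $|z|=1$.
With $w_\theta\coloneqq e^{-1/m+i\theta}$, Cauchy's formula gives
\begin{equation}
g_{[0,m)}(z)=\frac1{2\pi}\int_0^{2\pi}g(w_\theta)\sum_{\ell<m}(z/w_\theta)^\ell\,d\theta .
\end{equation}
By~\eqref{eq:mp}, $\|g(w_\theta)\|\le C\nu\sqrt m$.
The geometric sum has modulus at most $C\min(m,1/|z-e^{i\theta}|)$, and the mean of this bound is at most $C\ln(em)$.
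Thus $\|g_{[0,m)}(z)\|\le C\nu\sqrt m\ln(eL)$.
The same holds for $[L-m,L)$, because replacing $w$ by $1/w$ shows that the time reversal of $g$ also obeys~\eqref{eq:mp}.

Hence $\|y-x'\|_\w\le C\nu\ln(eL)$.
Apply Theorem~\ref{thm:main} with order $k+r$ to $x'$, and use $\|y-\hat x\|\le\|g\|+\|\hat x-x'\|$.
\end{proof}

\section{Discussion}\label{sec:discussion}
\noindent
For $d=1$ and constant confidence, Corollary~\ref{cor:gauss} exceeds the lower bound $\sigma^2k\log(eL/k)$ by a factor $\mathcal{O}(\log^2L)$.
Only one logarithm comes from making the estimate proper.
Indeed, by Lemma~\ref{lem:relax} the improper centre $\bar x$ has squared error $\mathcal{O}(\sigma^2k\log L\log(eL/k))$.
At constant confidence this removes the factor $\log^2(ek)$ from the bound of ref.~\cite{ostrovskii}.

Our results do not contradict the limits on resolving nodes.
They place $\hat x$ in a small ball around $x$ inside $\X_k$.
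If all members of that ball have nearly the same nodes, the roots of $q$ recover those nodes.
Otherwise liftProny returns one of several order-$k$ models that describe nearly the same signal.

Two questions remain open.
First, the returned nodes are complex, and we do not force them onto the unit circle when the true nodes lie there.
Second, we do not know whether the factor $\sqrt k$ in~\eqref{eq:ls} is necessary for polynomial-time algorithms with exactly $k$ terms.
We also note that the algorithm reads all $L$ samples, and that we have neither optimised its running time nor tested it numerically.

\section{Conclusions}\label{sec:conclusions}
\noindent
A sum of $k$ complex exponentials can be estimated from noisy samples by another such sum, in polynomial time and with minimax precision up to logarithmic factors.
No separation or conditioning assumption is needed.
LiftProny therefore removes the dependence on spectral spacing for a single series as well, provided the error is measured on the signal.

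\appendices

\section{Proof of Lemma~\ref{lem:search}}\label{app:search}
\noindent
Rescale so that $\|y\|=1$, and let $x\in\X_k$ satisfy $\|y-x\|_\w\le\lambda/4\le1$.
By~\eqref{eq:norms}, $\|x\|\le2\sqrt L$.
Let $q^\circ$ be an annihilator of $x$ with $\|q^\circ\|=1$.

We first move its roots away from the grid.
Put $\theta_0\coloneqq\delta/(8L^{3/2})$ and $r_0\coloneqq\theta_0/(4k)$.
The arcs $\{e^{i\theta}z:0\le\theta\le\theta_0\}$ with $z\in\T_{2L}$ are disjoint, and a disc of radius $r_0$ meets the unit circle in an arc of length at most $\pi r_0$.
Since $k\pi r_0<\theta_0$, there is a $\theta\in[0,\theta_0]$ for which $e^{i\theta}\T_{2L}$ has distance at least $r_0$ from every root of $q^\circ$.

If $u$ lies in this rotated grid, $|u'|=1$ and $\zeta$ is a root, then $|u'-\zeta|\le(3/r_0)|u-\zeta|$.
The maximum of $|q^\circ|$ on the unit circle is at least one.
Consequently, $q'(z)\coloneqq q^\circ(e^{i\theta}z)$ satisfies
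\begin{equation}
|q'(z)|\ge\beta\coloneqq(r_0/3)^k\qquad\text{on }\T_{2L}.
\end{equation}
This polynomial annihilates $x'[\ell]\coloneqq e^{i\theta\ell}x[\ell]$.
We have $\|x'-x\|\le L\theta_0\|x\|\le\delta/4$, and hence $\|y-x'\|_\w\le\lambda/2$.

Let $v_0$ be the vector that Lemma~\ref{lem:tele} assigns to $q'$ and $x'$.
Its norm is at most $\operatorname{poly}(L)$.
The matrix $v_0v_0^\dag$ satisfies each inequality in~\eqref{eq:sdp} with slack at least $\frac34\delta^2\beta^2$.
Each inequality is a linear functional of $M$ with norm at most $\operatorname{poly}(L,d)$.
For a suitable $\epsilon_0=\delta^2\beta^2/\operatorname{poly}(L,d)$, the Frobenius ball of Hermitian matrices with radius $\epsilon_0$ and centre $v_0v_0^\dag+2\epsilon_0\,\mathrm{Id}$ therefore lies in $\mathcal{K}_\lambda$.
It also lies within distance $R_0=\operatorname{poly}(L,d)$ of the origin.

A Hermitian matrix outside $\mathcal{K}_\lambda$ is separated from it by a violated inequality, or by a vector $a\ne0$ with $a^\dag Ma\le0$.
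The latter is obtained from an attempted Cholesky factorisation.
The ellipsoid method~\cite{gls}, started from the ball of radius $R_0$, thus finds a point of $\mathcal{K}_\lambda$ within $\mathcal{O}(n^4\ln(R_0/\epsilon_0))$ iterations.
Here $\ln(R_0/\epsilon_0)=\mathcal{O}(k\ln(Ld/\delta))$ does not depend on $x$, and we report failure when this number of iterations is exceeded.

\section{The weak-type inequality}\label{app:weak}
\noindent
We use Kolmogorov's argument for conjugate functions; see ref.~\cite{loomis} for the analogous statement on the line.
Let $S(z)=\sum_j1/(z-\zeta_j)$ have $D_1$ poles outside and $D_2$ poles inside the unit circle, with $D_1+D_2\le D$.
Define
\begin{equation}
f_1(z)\coloneqq\sum_{|\zeta_j|>1}\frac{\zeta_j+z}{\zeta_j-z},\quad f_2(z)\coloneqq\sum_{|\zeta_j|<1}\frac{1+\zeta_jz}{1-\zeta_jz}.
\end{equation}
Both functions are analytic on the closed unit disc, have non-negative real part there, and satisfy $f_i(0)=D_i$.
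For $a>0$, the harmonic function $\operatorname{Re}\bigl(f_i/(f_i+a)\bigr)$ is non-negative, is at least $\frac12$ where $|f_i|\ge a$, and has mean $D_i/(D_i+a)$ on the circle.
The set where $|f_i|\ge a$ therefore has normalised measure at most $2D_i/a$.

On the circle, $2zS(z)=D_1+D_2-f_1(z)+f_2(1/z)$.
If $A\ge D$ and $|S(z)|\ge A$, then $|f_1(z)|$ or $|f_2(1/z)|$ is at least $A/2$.
So the set where $|S|\ge A$ has measure at most $4D/A$.
For $A<D$ this bound is trivial.

\end{document}
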